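# The singular set of the minimal-slope solution of the J-equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Liu proved that the J-equation at the birational minimal slope has a unique solution $T$, smooth outside some proper analytic set. We determine the singular set of $T$ exactly, for every pair of Kähler classes and in every dimension. It is the union of the subvarieties whose restricted minimal slope is at least the minimal slope. In particular, it is analytic and depends only on the two classes. The potentials of $T$ fail to be $C^1$ near each of its points. We also compute all Lelong numbers of $T$ numerically.

## 1. Introduction

Let $X$ be a connected compact Kähler manifold of dimension $n\ge2$. Let $\alpha,\beta$ be Kähler classes, and fix Kähler forms $\kappa\in\alpha$, $\omega\in\beta$. Subvarieties are irreducible. A *model* is a modification $\pi:Y\to X$ with $Y$ a compact Kähler manifold. We omit $\pi^*$ in front of $\alpha,\beta,\omega$.

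A *test* is a Kähler class $L=\alpha-[D]$ on a model, with $D$ an effective real divisor. The map $\pi$ is then an isomorphism over $X\setminus\pi(\operatorname{Supp}D)$. For a subvariety $W\subseteq Y$ of dimension $p\ge1$, put
$$\mu_L(W)=p\,\frac{\beta L^{p-1}\cdot W}{L^p\cdot W},\qquad \mu_{\max}(L)=\sup_{W\subseteq Y}\mu_L(W).$$
The minimal slope of Datar–Mete–Song [DMS] is $\zeta=\inf_L\mu_L(Y)$; see [L, Lemma 4.1].

### Previous results

Datar–Mete–Song conjectured that there is a unique Kähler current $T\in\alpha$ with
$$n\,\omega\wedge\langle T^{n-1}\rangle=\zeta\langle T^n\rangle .$$
They proved this on surfaces, where the equation reduces to a Monge–Ampère equation. Liu [L] proved it in all dimensions. He also showed that $T$ is smooth, and is the smooth limit of the J-flow, outside *some* proper analytic set. That set is the pole set of an auxiliary subsolution, so it only bounds the singular set from above.

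The exact singular set is known when the pair is *semistable*, that is, $\mu_{\max}(\alpha)=\mu_\alpha(X)$. By Fu [Fu], this is equivalent to $\zeta=\mu_\alpha(X)$. In this case Fang–Ma [FM] proved that both the $C^\infty$- and the $C^2$-singular set of the potential equal the union of the $V\subsetneq X$ with $\mu_\alpha(V)=\mu_\alpha(X)$. Fu–Li–Zhang–Zhang [FLZZ] proved a null-locus theorem, and regularity off the null locus, for a large family of Hessian equations, again for semistable classes.

For unstable pairs with $n\ge3$, to my knowledge it was not known whether the singular set is analytic, or whether it is independent of $\omega$.

### New results

For a subvariety $V\subset X$ with $1\le\dim V<n$, define the *restricted minimal slope*
$$\zeta(V)=\lim_{a\downarrow\zeta}\ \inf\bigl\{\mu_L(\widetilde V):\ L=\alpha-[D]\text{ a test},\ \mu_{\max}(L)<a,\ V\not\subset\pi(\operatorname{Supp}D)\bigr\}.$$
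Here $\widetilde V$ is the strict transform and $\inf\varnothing=+\infty$. Thus either $\zeta(V)\le\zeta$ or $\zeta(V)=+\infty$. Set
$$\operatorname{Null}(\alpha,\beta)=\bigcup_{\zeta(V)\ge\zeta}V .$$
These definitions involve only intersection numbers.

**Theorem A.** *For every pair $(\alpha,\beta)$ and every Kähler form $\omega\in\beta$, the following sets coincide:*

1. *$\operatorname{Null}(\alpha,\beta)$;*
2. *the set of points with no neighbourhood on which $T$ is smooth;*
3. *the set of points with no neighbourhood on which $T$ has a $C^1$ potential;*
4. *for the J-flow $\kappa_t$ from any initial Kähler form in $\alpha$, the set of points $x$ such that $\sup_U\operatorname{tr}_\omega\kappa_t\to\infty$ for every neighbourhood $U$ of $x$.*

*This is a proper analytic set without isolated points. Each of its irreducible components $V$ satisfies $\zeta(V)\ge\zeta$.*

**Theorem B.** *For every prime divisor $E$ on a model, the generic Lelong number of $T$ along $E$ is*
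$$\nu(T,E)=\lim_{a\downarrow\zeta}\ \inf\{\operatorname{ord}_ED:\ L=\alpha-[D]\text{ a test},\ \mu_{\max}(L)<a\}.$$
*For a subvariety $V$ with $1\le\dim V<n$ there are three cases:*

- *if $\zeta(V)<\zeta$ and $V\not\subset\operatorname{Null}(\alpha,\beta)$, then $T$ is smooth near a general point of $V$;*
- *if $\zeta(V)<\infty$ and $V\subset\operatorname{Null}(\alpha,\beta)$, then $\nu(T,V)=0$, but the potential is not $C^1$ near any point of $V$;*
- *if $\zeta(V)=\infty$, then $\nu(T,V)>0$.*

For semistable pairs, Theorem A recovers the theorem of Fang–Ma and improves $C^2$ to $C^1$. One cannot replace $C^1$ by Lipschitz (Section 7).

### Method

Semistable classes are the analogue of nef classes, for which the extension method of Collins–Tosatti [CT] is available. The unstable case is analogous to the theorem of [ELMNP] on restricted volumes of big line bundles. It needs a different argument, because every subsolution has poles of a definite size.

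Suppose a component $V$ of the common pole set of all strict subsolutions has $\zeta(V)<\zeta$. We take a nearly optimal strict subsolution and decrease its poles near $V$. A Morse-type inequality (Section 4) turns the result into a new subsolution, with a definite gain in volume. Convexity of Okounkov bodies (Section 5) shows that there is no room for this gain.

## 2. Subsolutions

We use $dd^c=\frac{i}{2\pi}\partial\bar\partial$. The letters $c,C$ denote positive constants.

Let $A>0$ and $\gamma\ge0$ be Hermitian forms on a $p$-dimensional space. Let $P_q(A)$ be the sum of the $q$ largest eigenvalues of $\gamma$ relative to $A$. It is also the maximum of $\operatorname{tr}_{A|H}(\gamma|_H)$ over $q$-dimensional subspaces $H$, and it is convex and decreasing in $A$. Put $P=P_{p-1}$ and
$$f_a(A)=aA^p-p\,\gamma\wedge A^{p-1}=(a-\operatorname{tr}_A\gamma)A^p .$$
The condition $P(A)\le a$ means $aA^{p-1}-(p-1)\gamma\wedge A^{p-2}\ge0$. Hence $f_a$ is increasing on $\{P\le a\}$. Unless stated otherwise, $\gamma=\omega$. For a class $L$ on a model, we write $f_a(L)=aL^n-n\beta L^{n-1}$.

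A closed positive current $S\in\alpha$ *has level $a$* if its absolutely continuous part satisfies $S_{ac}>0$ and $P(S_{ac})\le a$ almost everywhere. Then $S\ge\omega/a$. A convex combination of currents has the corresponding convex combination of their levels.

If $S,S'$ have level $a$, so does the current $S\vee S'$ defined by the maximum of their potentials. Here we normalize the potentials so that they agree only on a null set. The claim then follows from plurifine locality.

Call $S$ *tame* if, on some model,
$$\pi^*S=\sigma_S+[D_S],$$
where $\sigma_S$ is smooth, $D_S$ is an effective $\mathbb Q$-divisor, and $\pi$ is an isomorphism outside $\operatorname{Pole}(S)=\pi(\operatorname{Supp}D_S)$. We put $L_S=\alpha-[D_S]$, which is nef, and we pull these data back freely to higher models. Rational convex combinations of tame currents are tame. For a $d$-dimensional subvariety $V\not\subset\operatorname{Pole}(S)$, put
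$$f_a(S;V)=\int_{V\setminus \operatorname{Pole}(S)}f_a(S|_V)=(aL_S^d-d\beta L_S^{d-1})\cdot\widetilde V .$$

An intersection number of nef classes does not decrease when a factor $L$ is replaced by a nef class $L'$ with $L'-L$ effective. In particular, all mixed intersection numbers of the classes $L_S$ and $\beta$ are uniformly bounded.

We use the following results of Liu.

**Theorem L** ([L, Theorems 1.1, 1.2, 7.4 and Section 8.2]). *The current $T$ satisfies $\operatorname{tr}_{T_{ac}}\omega=\zeta$ almost everywhere, and the J-flow converges weakly to $T$. There are currents of level less than $\zeta$. Let $B$ be any such current that has analytic singularities and is smooth off its poles. Then $T$ is less singular than $B$, and the flow converges to $T$ in $C^\infty_{loc}(X\setminus\operatorname{Pole}(B))$.*

### Regularization with linear loss

We sharpen Liu's form [L, Theorem 3.7] of Demailly's regularization [D]. A linear loss for a different regularization appears in [FM].

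**Lemma 2.1.** *There is $C=C(X,\kappa,\omega)$ with the following property. Let $q\in\{n-1,n\}$, and let $S=\kappa+dd^c\phi\ge0$ satisfy $P_q(S_{ac})\le a\le\zeta+1$ almost everywhere. For each integer $m\ge C$ there is a tame current $S_m=\kappa+dd^c\phi_m$, with analytic singularities of type $(\mathcal I(m\phi),1/m)$, such that:*

1. *$P_q(S_m)\le a+C/m$ off the poles;*
2. *$\phi_m\ge\phi-C/m$, and $\phi_m\to\phi$ locally uniformly on any open set where $\phi$ is finite and continuous;*
3. *$x\notin\operatorname{Pole}(S_m)$ if $\nu(S,x)<1/m$;*
4. *$\nu(S_m,E)\to\nu(S,E)$ for every prime divisor $E$ on a model.*

*Proof.* Fix finitely many small coordinate balls $U_i'\Subset U_i\Subset\Omega_i$, with the $U_i'$ covering $X$. On $\Omega_i$ write $\kappa=dd^c\rho_i$ and $u=\phi+\rho_i$. Let $K$ be the Bergman kernel of $L^2(\Omega_i,e^{-mu}d\lambda)$, and put $b=m^{-1}\log K(z,z)$.

Fix $w\in U_i$ with $K(w,w)>0$. Choose Kähler normal coordinates $\xi$ on $\Omega_i$, centred at $w$, in which $(b_{j\bar k}(w))$ is diagonal. Then $dd^c|\xi|^2=\omega$ at $w$, and
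$$dd^c|\xi|^2\le(1+C|\xi|^2)\,\omega\quad\text{on }\Omega_i .$$
Put $k=K(\cdot,w)/K(w,w)^{1/2}$. Then $d\mu=|k|^2e^{-mu}d\lambda$ is a probability measure.

As in [L, Lemma 3.3], the extremal property of the Bergman metric, applied to $\xi_jk$, gives $1\le m\,b_{j\bar j}(w)\int|\xi_j|^2d\mu$. By the reproducing property, $\bar\xi_jk$ is orthogonal to the holomorphic functions. It is therefore the minimal solution of $\bar\partial s=k\,d\bar\xi_j$, and Hörmander's estimate gives
$$m\int|\xi_j|^2d\mu\le\int\operatorname{tr}_{S_{ac}}\bigl(dd^c|\xi_j|^2\bigr)\,d\mu\le C.\tag{2.1}$$
To justify (2.1) for singular $u$, solve with the convolutions $u_\delta\downarrow u$ as weights and take a weak limit. Their Hessians are uniformly bounded below and converge to $S_{ac}$ almost everywhere, so dominated convergence applies.

Sum the first inequality of (2.1) over a set $J$ of $q$ indices, and then use the second:
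$$\sum_{j\in J}\frac1{b_{j\bar j}(w)}\le a\int(1+C|\xi|^2)\,d\mu\le a+\frac Cm .$$
Thus $P_q(dd^cb)\le a+C/m$ on $U_i$.

Put $v_i=b-\rho_i$. By localization of Bergman kernels [L, Lemma 3.4], $|v_i-v_j|\le C/m$ on $U_i\cap U_j$. The constant is uniform because $S\ge\omega/(\zeta+1)$.

Choose smooth $\vartheta_i$, equal to $1$ on $U_i'$ and to $-1$ near $\partial U_i$. Let $\phi_m$ be the regularized maximum, with parameter $\tau/4$, of the functions $v_i+\tau\vartheta_i$, where $\tau=C'/m$ and $C'$ is large. This is the gluing of [L, Theorem 3.7] with $C'/m$ in place of $m^{-1/2}$. As there, the result has the stated singularity type and a smooth remainder after principalization. The cutoffs change the Hessians by $O(1/m)$, so convexity of $P_q$ gives (1).

Demailly's estimates [D, Proposition 3.1] give (2), and Skoda's integrability theorem gives (3). By the change of variables formula, $\operatorname{ord}_E\mathcal I(m\phi)\ge m\nu(S,E)-C_E$. Together with (2), this gives (4). ∎

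Applying the lemma to a maximum gives the following.

**Domination.** *Given finitely many currents of level $a\le\zeta+1$ and $a'>a$, there is a tame current of level $a'$, with analytic singularities, that is less singular than all of them.*

Define
$$Z=\{x\in X:\ \nu(S,x)>0\text{ for every current }S\text{ of level less than }\zeta\}.$$

**Lemma 2.2.** *There are a rational $s_0\in(0,1)$ and a tame current $B_0$ of level $\zeta-s_0$, with analytic singularities, such that $\operatorname{Pole}(B_0)=Z$. The set $Z$ has no isolated points. There is $c>0$ such that*
$$\nu(S,x)\ge cs\qquad\text{if }x\in Z,\ 0<s\le s_0,\text{ and }S\text{ has level }\zeta-s.\tag{2.2}$$

*Proof.* By Lemma 2.1, $Z$ is the intersection of the pole sets of the tame currents of level less than $\zeta$. Finitely many of these suffice, and domination gives $B_0$.

Near an isolated pole, replace a local potential $\psi$ of $B_0$ by $\max(\psi,A|z|^2-A')$, with $A$ and then $A'$ large. This keeps the level and removes the pole, contradicting the definition of $Z$.

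For (2.2), take an integer $m\in(C/s,C/s+1]$. Then $S_m$ has level less than $\zeta$, so it has a pole at $x$. Hence $\nu(S,x)\ge1/m$. ∎

### Tests and currents

Let $T_m$ denote the regularizations of $T$ given by Lemma 2.1 with $q=n$. They satisfy $\operatorname{tr}_{T_m}\omega\le a_m:=\zeta+C/m$.

**Lemma 2.3.**

1. *On a model resolving $T_m$, there are tests $\alpha-[D_t]$ with $\mu_{\max}\le a_m/(1-t)$, $\pi(\operatorname{Supp}D_t)=\operatorname{Pole}(T_m)$, and $D_t\to D_{T_m}$ as $t\downarrow0$.*
2. *Let $L=\alpha-[D]$ be a test with $\mu_{\max}(L)<a$. There are tame currents $S$ with $\operatorname{tr}_S\omega\le\zeta+n(a-\zeta)$, such that $D_S$ has the same support as $D$ and is arbitrarily close to $D$.*

*Proof.* Both constructions are taken from [L].

(1) The principalization carries an effective exceptional divisor $E'$ and a Kähler form $\kappa'\in\alpha-[E']$. Use the Kähler form $(1-t)\sigma_{T_m}+t\kappa'$. The trace of $\omega$ relative to it is at most $a_m/(1-t)$, and this bound persists on every subvariety.

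(2) Put $\epsilon=a-\mu_L(Y)>0$ and $\omega'=\omega+\epsilon\theta$, where $\theta\in L$ is Kähler. The slope of $Y$ for $(L,[\omega'])$ is $a'=\mu_L(Y)+n\epsilon\le\zeta+n(a-\zeta)$. A proper subvariety $W$ of dimension $p$ has slope
$$\mu_L(W)+p\epsilon<a+(n-1)\epsilon=a'.$$
By Song's theorem [S], these strict inequalities imply that $\operatorname{tr}_\chi\omega'=a'$ has a Kähler solution $\chi\in L$. Thus $\operatorname{tr}_\chi\omega<a'$. Perturb the coefficients of $D$ to rational numbers, perturb $\chi$ accordingly, and take $S=\pi_*(\chi+[D])$. ∎

### Monotonicity

**Lemma 2.4.** *Let $S,S'$ have level $a$, with $S'$ tame and less singular than $S$. Then $\int_Xf_a(S_{ac})\le f_a(L_{S'})$. If $S$ is also tame and $V\not\subset\operatorname{Pole}(S)$, then $f_a(S;V)\le f_a(S';V)$.*

*Proof.* Work on a model $M$ resolving $S'$ in the first case, and on a resolution $M$ of $\widetilde V$ in the second. Let $p=\dim M$, and let $\omega_M$ be a Kähler form. Put $\sigma=\sigma_{S'}$ and $\Theta=\pi^*S-[D_{S'}]=\sigma+dd^cv\ge0$. Both $\sigma$ and $\Theta_{ac}$ satisfy $P\le a$ almost everywhere on $M$. We must show $\int f_a(\Theta_{ac})\le\int f_a(\sigma)$.

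For $\eta>0$ and generic $k$, put $\Theta_k=\sigma+\eta\omega_M+dd^c\max(v,-k)$. Then $\Theta_k\ge\eta\omega_M$ and $P((\Theta_k)_{ac})\le a$. By Jensen's inequality, its local convolutions $A$ of small radius satisfy $P(A)\le a+\eta$. If $x$ is the least eigenvalue of $\omega$ relative to $A$, then $\omega^p\ge x^pA^p$, so
$$f_{a+2\eta}(A)\ge(\eta-x)A^p\ge-\eta^{1-p}\omega^p .$$
Bedford–Taylor convergence and Fatou's lemma therefore give $f_{a+2\eta}(\Theta_k)\ge f_{a+2\eta}((\Theta_k)_{ac})$ as measures. Integrate, let $k\to\infty$, and apply Fatou's lemma again:
$$\int f_{a+2\eta}(\sigma+\eta\omega_M)\ge\int f_{a+2\eta}(\Theta_{ac}+\eta\omega_M)\ge\int f_a(\Theta_{ac}).$$
Now let $\eta\to0$. ∎

## 3. The potential is not $C^1$ along null subvarieties

**Proposition 3.1.** *Let $V$ be a subvariety of dimension $1\le d<n$. If $T$ has a $C^1$ potential $u$ near some point of $V$, then $\zeta(V)<\zeta$.*

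*Proof.* We may assume the point is a smooth point of $V$. Choose coordinates $(y,z,z')\in\mathbb C^d\times\mathbb C\times\mathbb C^{n-d-1}$ with $V=\{z=0,\ z'=0\}$. We work on the slice $z'=0$, $|y|\le1$, $|z|\le1$. There $T_m=dd^cu_m$ is smooth and $u_m\to u$ uniformly.

Let $A=dd^cu_m$, and let $A'$ be its restriction to $\mathbb C^d$. Let $e\in\partial_z+\mathbb C^d$ be $A$-orthogonal to $\mathbb C^d$. Then $|e|_A^2\le|\partial_z|_A^2$ and $|e|^2_\omega\ge c$. Since $\operatorname{tr}_A\omega=\operatorname{tr}_{A'}\omega+|e|_\omega^2/|e|_A^2$, we obtain
$$\operatorname{tr}_{A'(y,z)}\omega|_V(y)\le a_m+C|z|-\frac c{(u_m)_{z\bar z}}.\tag{3.1}$$

Let $\epsilon>0$. For small $\rho$ and all $m\ge m(\rho)$, the function $u_m(y,\cdot)$ is within $\epsilon\rho$ of a real affine function on $|z|\le\rho$, uniformly in $y$. Fix a smooth radial probability density $\varrho$ with compact support in the unit disc, and put
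$$v_m(y)=\int u_m(y,\rho z)\varrho(z)\,d\lambda(z).$$
Then $|v_m-u_m(\cdot,0)|\le2\epsilon\rho$. Integration by parts gives
$$\int(u_m)_{z\bar z}(y,\rho z)\varrho(z)\,d\lambda=\rho^{-2}\int u_m(y,\rho z)\varrho_{z\bar z}\,d\lambda\le C\epsilon/\rho .$$

Put $w_m=v_m+\rho(\tfrac12-|y|^2)$. Averaging (3.1) and using Jensen's inequality on both sides, we get
$$\operatorname{tr}_{dd^cw_m}\omega|_V\le a_m+C\rho-c\rho/\epsilon ,$$
with $c,C$ independent of $\epsilon,\rho,m$. Fix $\epsilon<1/16$ so small that the right side is at most $a_m-\rho$, and then fix $\rho$.

We have $w_m\ge u_m(\cdot,0)+\rho/8$ on $|y|\le1/2$, and $w_m\le u_m(\cdot,0)-\rho/8$ near $|y|=1$. So a regularized maximum $h_m$ of the two functions equals $w_m$ on the first set and $u_m(\cdot,0)$ on the second. It satisfies $\operatorname{tr}_{dd^ch_m}\omega|_V\le a_m$. Since $f_{a_m}(T_m|_V)\ge0$, Stokes' theorem gives
$$f_{a_m}(T_m;V)\ge\int_{|y|<1}f_{a_m}(dd^ch_m)\ge\rho\int_{|y|<1/2}(dd^cw_m)^d\ge c\rho .$$
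Also $L_{T_m}^d\cdot\widetilde V\le\alpha^d\cdot V$. Lemma 2.3(1), with $m\to\infty$, yields $\zeta(V)\le\zeta-c\rho/(\alpha^d\cdot V)$. ∎

## 4. A Morse-type inequality with negative mass

Below the level $\zeta$, the mass $f_a(L)$ is negative. The next result produces subsolutions in that range. Combining Lamari's duality [La] with Yau's theorem is an idea of Chiose [Chi] and Popovici [P], also used in [L]. Compare the transcendental Morse inequality proved by Tosatti [To]. The convexity in (c) below goes back to G. Chen [Ch].

**Proposition 4.1.** *Let $(Y,\gamma)$ be a connected compact Kähler $n$-fold, and define $P$ and $f_a$ using $\gamma$. Let $L$ be a Kähler class, $a>0$, and $b=(n-1)/a$. Assume*
$$L^n>b^n\int_Y\gamma^n,\qquad h:=\frac{f_a(L)}{\int_Y\gamma^n}\ge-\frac{b^{n-1}}n .$$
*Then there is a closed positive current $Q\in L$ with $P(Q_{ac})\le a$ and $f_a(Q_{ac})\ge h\gamma^n$ almost everywhere.*

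*Proof.* In a $\gamma$-unitary frame, $f_a(A)=g(A)\gamma^n$, where $g(A)=\det A\,(a-\operatorname{tr}A^{-1})$. Let $\mathcal U=\{A>0:P(A)<a\}$.

Write $W=A^{-1}$, with eigenvalues $x_1\ge\dots\ge x_n$. Put $\ell=a-\operatorname{tr}W$ and $\hat H=A^{-1/2}HA^{-1/2}$. Then
$$g'(A)H=\det A\,\operatorname{tr}\bigl((\ell I+W)\hat H\bigr),$$
$$\frac{g''(A)(H,H)}{\det A}=\ell\bigl((\operatorname{tr}\hat H)^2-\operatorname{tr}\hat H^2\bigr)+2\operatorname{tr}\hat H\operatorname{tr}(W\hat H)-2\operatorname{tr}(W\hat H^2).$$
The gradient $\nabla g(A)$ is positive definite exactly when $\ell I+W>0$, that is, when $A\in\mathcal U$. We need four facts.

**(a) The map $\nabla g$ is a diffeomorphism from $\mathcal U$ onto the positive definite matrices.**

On the hyperplane $\operatorname{tr}\hat H=0$, the Hessian equals $-\det A\operatorname{tr}((\ell I+2W)\hat H^2)$, which is negative definite. At $\hat H=I$ it equals $(n-1)\det A\,(n\ell+2\operatorname{tr}W)>0$. So it is nondegenerate.

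One eigenvalue of $\nabla g$ is $(a-x_2-\dots-x_n)/(x_2\cdots x_n)$. Since $x_2+\dots+x_{n-1}\le\frac{n-2}{n-1}a$, this eigenvalue tends to infinity as $x_n\to0$. Hence $A$ is bounded when $\nabla g(A)$ is. Also $A\ge I/a$, and $\nabla g$ is degenerate on $\partial\mathcal U$. Thus $\nabla g$ is a proper local diffeomorphism between convex open sets, which proves (a).

Moreover, $\det A\to\infty$ as $|\nabla g(A)|\to\infty$. As $\nabla g(A)\to0$ we have $A\to bI$, the only zero of $\nabla g$ in $\overline{\mathcal U}$.

**(b) If $A\in\mathcal U$, $\Omega>0$ and $\det\Omega=\det A$, then $g(\Omega)\le g(A)+g'(A)(\Omega-A)$.**

Indeed, $\operatorname{tr}\log\hat\Omega=0$, so
$$\frac{g(\Omega)-g(A)}{\det A}=\operatorname{tr}\bigl(W(I-\hat\Omega^{-1})\bigr)\le\operatorname{tr}\bigl((\ell I+W)\log\hat\Omega\bigr)\le\operatorname{tr}\bigl((\ell I+W)(\hat\Omega-I)\bigr).$$

**(c) The closed set $\mathcal K=\{A\in\overline{\mathcal U}:g(A)\ge h\}$ is convex and stable under adding semipositive matrices.**

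On $\overline{\mathcal U}$, the arithmetic–geometric mean inequality gives $1/\det A\le x_nb^{1-n}$. The Hessian of $\operatorname{tr}A^{-1}+h/\det A$ is therefore
$$2\operatorname{tr}(W\hat H^2)+\frac h{\det A}\bigl((\operatorname{tr}\hat H)^2+\operatorname{tr}\hat H^2\bigr)\ge\Bigl(2-\frac{n+1}n\Bigr)x_n\operatorname{tr}\hat H^2\ge0 .$$
The set $\mathcal K$ is a sublevel set of this function. Stability follows from $\nabla g\ge0$.

**(d) For $A\in\mathcal U$ there is $A^*\in\mathcal K$ with $g(A)+g'(A)(A^*-A)=h$.**

Let $e$ be a unit vector. Along the line $A+t\,ee^*$, the polynomial $g$ is affine with positive slope. Let $A^*$ be the point where $g=h$. If $t\ge0$, then $A^*\in\mathcal U$. If $t<0$, then $g\ge h$ on the segment from $A$ to $A^*$. On $\partial\mathcal U$ we have $g=-x_n\det A\le-b^{n-1}<h$, so the segment stays in $\mathcal U$.

**Duality.** Let $\mathscr C$ be the set of positive $(1,1)$-currents $U$, not necessarily closed, with $U_{ac}\in\mathcal K$ almost everywhere. By (c), this condition means that all mollifications of the coefficient matrix, in local unitary frames, lie in $\mathcal K$. So $\mathscr C$ is convex and weakly closed.

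Let $\mathscr F$ be the weakly closed affine space of closed real $(1,1)$-currents in $L$. If a net $U_j-S_j$ in $\mathscr C-\mathscr F$ converges, pairing with $\gamma^{n-1}$ eventually bounds the masses of the $U_j$. Hence $\mathscr C-\mathscr F$ is weakly closed.

Suppose $\mathscr C\cap\mathscr F=\varnothing$. The Hahn–Banach theorem gives a smooth real $(n-1,n-1)$-form $\Sigma$ with $\int(U-S)\wedge\Sigma\ge1$ on $\mathscr C\times\mathscr F$. Varying $S$ gives $dd^c\Sigma=0$, and adding positive currents to $U$ gives $\Sigma\ge0$. After adding a small multiple of $\gamma^{n-1}$, we have $\Sigma>0$ and
$$\int(U-S)\wedge\Sigma>0\qquad(U\in\mathscr C,\ S\in\mathscr F).\tag{4.1}$$

By (a), for each $t>0$ there is a smooth form $A_t$ with values in $\mathcal U$ such that $(g'(A_t)H)\gamma^n=tH\wedge\Sigma$ for all $H$. The integral $\int A_t^n$ is continuous in $t$. It tends to $b^n\int\gamma^n$ as $t\to0$ and to infinity as $t\to\infty$. Choose $t$ with $\int A_t^n=L^n$.

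By Yau's theorem there is a Kähler form $\Omega\in L$ with $\Omega^n=A_t^n$. Apply (d) with a measurable unit field $e$ to get a bounded measurable form $A^*\in\mathscr C$. By (b) and (d),
$$f_a(\Omega)-h\gamma^n\le t\,(\Omega-A^*)\wedge\Sigma .$$
The left side has integral zero. This contradicts (4.1). ∎

## 5. Okounkov bodies adapted to a subvariety

Consider a complete flag $Y_1\supset\dots\supset Y_n$ of connected submanifolds of a compact Kähler manifold. A closed positive current $S$ with analytic singularities (rational coefficient, bounded remainder) has a valuation vector $\mathbf v(S)\in\mathbb R^n_{\ge0}$, additive in $S$. Its first entry is $\nu(S,Y_1)$. The others are defined inductively from $(S-\nu(S,Y_1)[Y_1])|_{Y_1}$. We use two results of Darvas–Reboulet–Witt Nyström–Xia–Zhang.

- For a big class $\xi$, the closure of $\{\mathbf v(S):S\in\xi\}$ is a convex body of volume $\operatorname{vol}(\xi)/n!$ [DRWXZ, Theorem 1.1].
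- Every modification is dominated by one to which the flag lifts. Under pull-back, valuation vectors change by a unipotent triangular matrix that preserves the first coordinate [DRWXZ, Section 4].

Fix a subvariety $V\subset X$ of dimension $d\ge1$ and codimension $r\ge1$. Take an embedded resolution of $V$, and blow up a point of the strict transform. The new strict transform $V'$ contains a complete flag $V_1\supset\dots\supset V_d$, with $V_1\cong\mathbb P^{d-1}$.

Blow up $V'$ to obtain a model $\hat X$ with a divisor $E\to V'$, which is a $\mathbb P^{r-1}$-bundle. We use the flag
$$E\supset E|_{V_1}\supset\dots\supset E|_{V_d}=\mathbb P^{r-1}\supset\mathbb P^{r-2}\supset\dots\supset\{\mathrm{pt}\}.$$
Name the coordinates $(x_1,y_1,\dots,y_d,x_2,\dots,x_r)$ and group them as $(x,y)\in\mathbb R^r\times\mathbb R^d$. For a class pulled back from $X$, the current induced on $\mathbb P^{r-1}$ has degree $x_1$. Hence
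$$0\le x_j\le x_1\qquad(1\le j\le r).\tag{5.1}$$
Let $F$ denote the pull-back of $E$ to higher models.

By lifting the flag and undoing the unipotent matrix, we define $\mathbf v(S)$ for every closed positive current on $X$ that has analytic singularities on some model. Let $\xi$ be a Kähler class on $X$, and let $D\ge0$ be a $\mathbb Q$-divisor on a model, with $\xi-[D]$ big. Let $\Delta(\xi,D)$ be the closure of the set of $\mathbf v(S)$, over such currents $S\in\xi$ with $\pi^*S\ge[D]$. Then $\Delta(\xi,D)$ is a convex body, and
$$n!\,|\Delta(\xi,D)|=\operatorname{vol}(\xi-[D]).\tag{5.2}$$
Indeed, each sufficiently high model with a lifted flag contributes a unimodular affine image of the Okounkov body of $\xi-[D]$. These bodies increase with the model and have the same positive volume, so they coincide.

**Lemma 5.1.** *Let $0\le D'\le D$ be $\mathbb Q$-divisors on a model above $\hat X$, with $\alpha-[D]$ big. Suppose $D\le tF$ along every component of $D-D'$. Then, for $\xi=\alpha+\tau\beta$ with $0\le\tau\le1$,*
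$$\Delta(\xi,D')\setminus\Delta(\xi,D)\subset\{x_1\le t\},\qquad 0\le\operatorname{vol}(\xi-[D'])-\operatorname{vol}(\xi-[D])\le Ct^r,$$
*where $C$ depends only on $\alpha,\beta$ and the flag.*

*Proof.* If $\pi^*S\ge[D']$ and $\nu(S,E)>t$, then also $\pi^*S\ge t[F]$. Siu's decomposition gives $\pi^*S\ge[D]$. This proves the inclusion. All the bodies lie in the compact set $\Delta(\alpha+\beta,0)$, so (5.1) and (5.2) give the estimate. ∎

For tame $S$ of finite level, put $\Delta(S)=\Delta(\alpha,D_S)$. This body grows when $S$ becomes less singular, and $\Delta(\frac{S+S'}2)\supset\frac12(\Delta(S)+\Delta(S'))$. Therefore
$$\mathcal D=\overline{\{(s,x,y):\ |s|\le s_0,\ (x,y)\in\Delta(S)\text{ for some tame }S\text{ of level }\zeta-s\}}$$
is compact and convex. Let $\Delta_s$ be its slice at $s$.

The next lemma says that, near $x=0$, these slices vary linearly in $s$ to leading order.

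**Lemma 5.2.** *Fix $K>0$ and put $\Pi_s=\{x_1\le Ks\}$. As $s\downarrow0$,*
$$|\Delta_{s-2s^2}\cap\Pi_s|\le\bigl|\tfrac12(\Delta_0+\Delta_{2s})\cap\Pi_s\bigr|+o(s^r).$$

*Proof.* Put
$$\Lambda=\{y:(0,y)\in\Delta_0\},\qquad \Gamma=\{x/s:\ s>0,\ (x,y)\in\Delta_s\cap\Pi_s\}\subset[0,K]^r .$$
By compactness of $\mathcal D$, for small $s$ the $y$-projection of $\Delta_s\cap\Pi_s$ lies in any given neighbourhood of $\Lambda$. Hence $|\Delta_s\cap\Pi_s|\le s^r(|\Gamma||\Lambda|+o(1))$. Apply this at $s'=s-2s^2$. By (5.1), the part of $\Delta_{s'}$ in $\Pi_s\setminus\Pi_{s'}$ has volume $O(s^{r+1})$. So the left side of the claim is at most $s^r(|\Gamma||\Lambda|+o(1))$.

Conversely, let $x\in\Gamma$ and $y\in\operatorname{int}\Lambda$. Choose $(s_1,s_1x,y^*)\in\mathcal D$ with $s_1>0$, and put $t=2s/s_1$. For small $s$ we have $y'=(y-ty^*)/(1-t)\in\Lambda$. Hence
$$(2s,2sx,y)=t(s_1,s_1x,y^*)+(1-t)(0,0,y')\in\mathcal D .$$
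Since $(0,y)\in\Delta_0$, the point $(sx,y)$ lies in $\frac12(\Delta_0+\Delta_{2s})\cap\Pi_s$. By Fatou's lemma, this set has volume at least $s^r(|\Gamma||\Lambda|-o(1))$. ∎

## 6. The components of $Z$ are null

**Proposition 6.1.** *Every irreducible component $V$ of $Z$ satisfies $\zeta(V)\ge\zeta$.*

*Proof.* By Lemma 2.2, $d=\dim V\ge1$. We use the notation of Section 5. Assume $\zeta(V)<\zeta$.

Resolve $B_0$ on a fixed model above $\hat X$. The components of $D_{B_0}$ with image $V$ lie in $\operatorname{Supp}F$. Let $Z'$ be the union of the images of the other components. Since $V$ is a component of $Z$, we have $V\not\subset Z'$. After principalizing the ideal of $Z'$,
$$D_{B_0}\le K_0F+\Psi_0,\qquad C_0\alpha-[\Psi_0]\text{ is nef},\tag{6.1}$$
where $\Psi_0$ is the divisor of a power of that ideal and $K_0,C_0>0$ are constants. Put $K=4K_0/s_0$.

Let $s>0$ be small and rational, and put $\theta=2s/s_0$. All constants below are independent of $s$.

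**Step 1: a nearly optimal strict subsolution.** By the assumption and Lemma 2.3(2), there is a tame current $S_0$ with
$$\operatorname{tr}_{S_0}\omega\le\zeta+s^2/2,\qquad V\not\subset\operatorname{Pole}(S_0),\qquad f_\zeta(S_0;V)\ge c .$$
For the last inequality we use $S_0\ge\omega/(\zeta+1)$, which bounds $L_{S_0}^d\cdot\widetilde V$ from below.

By compactness of the slices and domination, there are tame currents $S$ and $B$, with analytic singularities, as follows.

- $S$ has level $a_S=\zeta+s^2$ and is less singular than $S_0$. The $s^{r+1}$-neighbourhood of $\Delta(S)$ contains $\Delta_0$.
- $B$ has level $a_B=\zeta-2s+s^2$ and is less singular than $(1-\theta)S_0+\theta B_0$. The $s^{r+1}$-neighbourhood of $\Delta(B)$ contains $\Delta_{2s}$.

Put $R=(S+B)/2$. It has level $a=\zeta-s+s^2$. The $s^{r+1}$-neighbourhood of the convex body $\Delta(R)$ contains $\frac12(\Delta_0+\Delta_{2s})$, and its volume exceeds $|\Delta(R)|$ by $O(s^{r+1})$. So Lemma 5.2 gives
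$$|\Delta_{s-2s^2}\cap\Pi_s|\le|\Delta(R)\cap\Pi_s|+o(s^r).\tag{6.2}$$

The current $R_0=(1-\theta/2)S_0+(\theta/2)B_0$ has level $a$ and is more singular than $R$. We have $f_{\zeta+s^2/2}(L_{S_0})\ge0$, and all mixed intersection numbers are bounded. Lemma 2.4 therefore gives
$$f_a(L_R)\ge f_a(L_{R_0})\ge-Cs,\qquad f_{a_S}(S;V)\ge c.\tag{6.3}$$

**Step 2: a nef variation localized near $V$.** Put $\Psi=D_{S_0}+\theta\Psi_0$. By (6.1), for small $s$,
$$D_R\le\Psi+\theta K_0F,\qquad 2\alpha-[\Psi]\text{ is nef}.$$
Choose a model $Y$, a composition of blow-ups with smooth centres dominating all previous models, on which
$$D_R-2\Psi=G-G',\qquad G,G'\ge0\text{ with disjoint supports}.$$
To obtain it, principalize $\mathcal O(-kD_R)+\mathcal O(-2k\Psi)$ for a divisible $k$. Note that $G\le D_R$. Put
$$D_\lambda=D_R-\lambda G,\qquad L_\lambda=\alpha-[D_\lambda].$$

The class $L_\lambda-\lambda[G]=L_R$ is nef. Since $\sigma_R\ge\omega/\zeta$, there is a constant $\lambda_0\in(0,1)$ such that
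$$L_\lambda-\lambda[G']=\bigl((1-\lambda)L_R-3\lambda\alpha\bigr)+2\lambda(2\alpha-[\Psi])$$
is also nef for $0\le\lambda\le\lambda_0$. After adding any Kähler class, $L_\lambda$ thus contains two Kähler currents with disjoint pole sets. Their regularized maximum is a Kähler form. Hence $L_\lambda$ is nef.

Along a component of $G$ we have $\Psi<D_R/2$, so $D_R\le2\theta K_0F=KsF$ there. For rational $\lambda$, Lemma 5.1 gives
$$\Delta(\alpha,D_\lambda)\setminus\Delta(R)\subset\Pi_s.\tag{6.4}$$
It also shows that the polynomial $(L_\lambda+\tau\beta)^n-(L_R+\tau\beta)^n$ in $(\lambda,\tau)$ is bounded by $Cs^r$ on $[0,\lambda_0]\times[0,1]$. All its coefficients are therefore $O(s^r)$. Taking the coefficients of $\tau^0$ and $\tau^1$, we get
$$f_a(L_\lambda)-f_a(L_R)\ge n\lambda\int_G\Xi-C\lambda^2s^r,\qquad \Xi=a\sigma_R^{n-1}-(n-1)\omega\wedge\sigma_R^{n-2}.\tag{6.5}$$

**Step 3: the first variation is of order $s^r$.** We claim that
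$$\int_G\Xi\ge cs^r.\tag{6.6}$$
Since $R$ has level $a$, we have $\Xi\ge0$. It suffices to consider the prime divisors $H\subset Y$ with $\pi(H)=V$. The divisors $D_S$ and $\Psi$ do not contain them. So the coefficient of $H$ in $G$ is $b_H/2$, where $b_H$ is its coefficient in $D_B$.

Work at a general point of $H$, where $H\to V$ is a submersion and $\sigma_S$ is the pull-back of the smooth form $S$. Let $\omega_Y$ be a Kähler form. For $\eta>0$, put
$$A_1=(\sigma_S+\eta\omega_Y)|_H,\qquad A_2=(\sigma_B+\eta\omega_Y)|_H,\qquad A=\tfrac12(A_1+A_2).$$
The bound $P(\sigma_B+\eta\omega_Y)\le a_B$ holds on all of $Y$ by continuity, so $\operatorname{tr}_{A_2}\omega\le a_B$. The quotient metric induced by $A_1$ on $TV$ dominates $S|_V$, so $\operatorname{tr}_{A_1}\omega\le\operatorname{tr}_{S|V}(\omega|_V)\le a_S$. By convexity,
$$a-\operatorname{tr}_A\omega\ge\tfrac12\bigl(a_S-\operatorname{tr}_{S|V}(\omega|_V)\bigr)\ge0 .$$
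Also $A^{n-1}\ge2^{1-n}\sigma_S^d\wedge\sigma_B^{r-1}$ on $H$. Multiplying and letting $\eta\to0$ gives
$$\Xi|_H\ge2^{-n}\,\pi^*f_{a_S}(S|_V)\wedge\sigma_B^{r-1}.\tag{6.7}$$

Let $B$ have singularity type $(\mathcal I,1/m)$. Since $Z\subset\operatorname{Pole}(B)\subset Z\cup\operatorname{Pole}(S_0)$, the zero set of $\mathcal I$ equals $V$ near a general point of $V$. Take a local holomorphic family of $r$-dimensional slices $N_y$ transverse to $V$, with $y\in V$. For almost every $y$, the preimage $\pi^{-1}(N_y)$ is a smooth modification of $N_y$, and it principalizes $\mathcal I|_{N_y}$.

On $H_y=H\cap\pi^{-1}(y)$, the form $\sigma_B$ represents $-[D_B]$. The intersection formula for the Hilbert–Samuel multiplicity $e$ [Ful, §4.3] gives
$$\sum_Hb_H\int_{H_y}\sigma_B^{r-1}=m^{-r}e(\mathcal I|_{N_y})\ge\nu(B,y)^r\ge cs^r .$$
The first inequality holds because $\mathcal I\subset\mathfrak m_y^{m\nu(B,y)}$, and the second is (2.2). Integrating (6.7) along the fibres and using (6.3) proves (6.6).

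By (6.5) and (6.6), there is a rational $\lambda\in(0,\lambda_0]$, independent of $s$, with
$$f_a(L_\lambda)\ge f_a(L_R)+c_1s^r.\tag{6.8}$$

**Step 4: a better subsolution.** Put $b=(n-1)/a$. The level of $R$ gives $\operatorname{tr}_R\omega\le na/(n-1)$, and hence $L_R^n\ge b^n\beta^n$. Since $\beta L_\lambda^{n-1}\ge\beta L_R^{n-1}$, (6.8) gives $L_\lambda^n>b^n\beta^n$. By (6.3), $f_a(L_\lambda)>-b^{n-1}\beta^n/n$ for small $s$.

Fix such an $s$. We write $o_\delta(1)$ for terms that tend to zero as $\delta\downarrow0$ with $s$ fixed.

Choose an effective $\mathbb Q$-divisor $E_Y$ with $\alpha-[E_Y]$ Kähler on $Y$. For small rational $\delta>0$, Proposition 4.1 applies to the Kähler class $(1-\delta)L_\lambda+\delta(\alpha-[E_Y])$ and the Kähler form $\gamma=\omega+\delta\omega_Y$. Add $[(1-\delta)D_\lambda+\delta E_Y]$ to the resulting current and push forward to $X$. Since $\omega\le\gamma$, we obtain a current $Q\in\alpha$ of level $a$ with
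$$\pi^*Q\ge(1-\delta)[D_\lambda],\qquad \int_Xf_a(Q_{ac})\ge f_a(L_\lambda)-o_\delta(1).$$

Regularize $Q\vee R$ by Lemma 2.1, with $m$ large. This gives a tame current $S'$ of level $a+\delta$, less singular than $Q$ and $R$. By part (4) of that lemma and $D_R\ge D_\lambda$, we may arrange that $\pi^*S'\ge(1-2\delta)[D_\lambda]$.

We have $\beta L_{S'}^{n-1}\ge\beta L_R^{n-1}$ and $L_{S'}^n\le\alpha^n$. So Lemma 2.4, at level $a+\delta$, and (6.8) give
$$a(L_{S'}^n-L_R^n)\ge f_a(L_{S'})-f_a(L_R)\ge c_1s^r-o_\delta(1).$$
Thus $\Delta(R)\subset\Delta(S')$, and by (5.2) the difference has volume at least $cs^r-o_\delta(1)$.

Both $\Delta(S')$ and $\Delta(\alpha,D_\lambda)$ lie in $\Delta(\alpha,(1-2\delta)D_\lambda)$. The volume of this last body is $|\Delta(\alpha,D_\lambda)|+o_\delta(1)$. By (6.4), the part of $\Delta(S')\setminus\Delta(R)$ outside $\Pi_s$ therefore has volume $o_\delta(1)$.

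Take $\delta\le s^2$ sufficiently small. Then $\Delta(S')\subset\Delta_{s-2s^2}$, and
$$|\Delta_{s-2s^2}\cap\Pi_s|\ge|\Delta(S')\cap\Pi_s|\ge|\Delta(R)\cap\Pi_s|+\tfrac c2s^r .$$
For small $s$ this contradicts (6.2). ∎

## 7. Proofs of the theorems

**Proof of Theorem A.** Let $\operatorname{Sing}_\infty$ and $\operatorname{Sing}_1$ be the sets in (2) and (3). Then
$$\operatorname{Null}(\alpha,\beta)\subset\operatorname{Sing}_1\subset\operatorname{Sing}_\infty\subset Z\subset\operatorname{Null}(\alpha,\beta).$$
The first inclusion is Proposition 3.1, and the second is trivial. The third is Theorem L applied to $B_0$, and the fourth is Proposition 6.1. Lemma 2.2 and Proposition 6.1 also give the last two assertions of the theorem.

Off $Z$ the flow converges smoothly, so the set in (4) lies in $Z$. Conversely, suppose $\operatorname{tr}_\omega\kappa_{t_j}$ is uniformly bounded on a neighbourhood of $x$ for some sequence $t_j\to\infty$. Then $T\le C\omega$ there. Its potential has bounded Laplacian and is therefore $C^1$, so $x\notin Z$. ∎

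**Proof of Theorem B.** Let $\nu_E$ denote the right side of the formula. Since $T_m$ is less singular than $T$, Lemma 2.3(1) gives $\nu_E\le\nu(T,E)$.

Conversely, let $L=\alpha-[D]$ be a test with $\mu_{\max}(L)<a$, where $a$ is close to $\zeta$. Take $S$ from Lemma 2.3(2), and put $\theta=2n(a-\zeta)/s_0$. The current $(1-\theta)S+\theta B_0$ has level less than $\zeta$. By Lemma 2.1 and Theorem L, $T$ is less singular than it. Letting $D_S\to D$ gives
$$\nu(T,E)\le\operatorname{ord}_ED+\theta\,\nu(B_0,E).$$
Take the infimum over tests and let $a\downarrow\zeta$. This proves the formula.

If $\zeta(V)<\infty$, apply the formula to the divisor $E$ of Section 5. It gives $\nu(T,V)=\nu(T,E)=0$. Conversely, if $\nu(T,V)=0$, then $V\not\subset\operatorname{Pole}(T_m)$ by Lemma 2.1(3), so $\zeta(V)<\infty$ by Lemma 2.3(1). The three cases now follow from Theorem A. ∎

**The semistable case.** Here the trivial test $L=\alpha$ has $\mu_{\max}=\zeta$, so $\zeta(V)\le\mu_\alpha(V)$. By Lemma 2.3(2), it also gives smooth forms of every level $a>\zeta$. Lemma 2.4 then shows that $f_a(S;V)\le(a\alpha^d-d\beta\alpha^{d-1})\cdot V$ for every tame $S$ of level $a$ with $V\not\subset\operatorname{Pole}(S)$. Hence $\zeta(V)=\zeta$ exactly when $\mu_\alpha(V)=\zeta$, and $\operatorname{Null}(\alpha,\beta)$ is the locus of [FM].

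**Sharpness of $C^1$.** Let $X$ be a Kummer surface, and let $\omega_0$ be the pull-back of a flat orbifold metric. Near the sixteen exceptional curves, $\omega_0$ has the Lipschitz potential $|z_1|(1+|z_2|^2)$, and its class is nef. Let $\omega$ be a Ricci-flat Kähler form, scaled so that $\omega^2=\omega_0^2$.

Then $T=\omega+\omega_0$ satisfies $T^2=2\omega\wedge T$. The pair $([T],[\omega])$ is semistable with $\zeta=1$, so $T$ is its minimal-slope solution. It has Lipschitz potentials everywhere, yet it is singular along the sixteen curves.
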